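\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,enumerate,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\def\NN{\mathbb N}
\def\ZZ{\mathbb Z}
\def\triv{\{1\}}

\title[Simple groups are not limits of discrete subgroups]{Compactly generated simple groups are not limits of discrete subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is shown that a non-discrete, compactly generated, topologically simple, locally compact group is never a Chabauty limit of discrete subgroups. For connected groups this is a classical consequence of a theorem of Zassenhaus. For totally disconnected groups it completes work of Caprace and Le~Boudec, who reduced the problem to groups that are locally pro-$p$. The result is deduced from a bound on the order of a finite vertex stabiliser in a vertex-transitive graph. The proof of the bound is elementary and does not use the classification of finite simple groups.
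\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The closed subgroups of a locally compact group $G$ form a compact space under the Chabauty topology, and $G$ is \emph{approximable by discrete subgroups} if it lies in the closure of the set of its discrete subgroups. The real line is approximable, being the limit of the groups $\frac1n\ZZ$. Among connected Lie groups such behaviour is rare: it follows from the theorem of Zassenhaus~\cite{Zas} that an approximable connected Lie group is nilpotent, see~\cite{Toy,Kur}. In particular, no simple Lie group is approximable.

The totally disconnected counterparts of the simple Lie groups are the non-discrete, compactly generated, topologically simple, totally disconnected, locally compact groups. They include simple algebraic groups over non-archimedean local fields, complete Kac--Moody groups and many groups acting on trees~\cite{CRW}, and they fall into uncountably many local isomorphism classes~\cite{Cas}. The argument used for Lie groups does not carry over to them. For instance, the automorphism group of a tree may contain uniform lattices with arbitrarily small covolume~\cite{BK}.

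In~\cite{CLB}, Caprace and Le~Boudec took up the question of whether such a group can be approximable by discrete subgroups. They proved that an approximable one must have an open pro-$p$ subgroup that is not topologically finitely generated. Le~Boudec and Reid~\cite{LBR} obtain a pro-$p$ locally normal subgroup under weaker hypotheses and apply this to commensurators of lattices. The locally pro-$p$ case was left open. It contains the simple subgroup of index~$2$ in the automorphism group of the trivalent tree, for which the answer comes from Goldschmidt's classification of amalgams~\cite{Gol}.

Our main result, Theorem~\ref{thm:main}, is that no non-discrete, compactly generated, topologically simple, locally compact group $G$ is approximable by discrete subgroups. Equivalently, there are non-empty open sets $O_1,\dots,O_k\subseteq G$ such that $\langle g_1,\dots,g_k\rangle$ is non-discrete whenever $g_i\in O_i$ for each~$i$. In the totally disconnected case we prove more. Simplicity may be weakened to a cocompactness condition on normal subgroups, and the discrete groups may be taken from the full automorphism group of a Cayley--Abels graph of~$G$.

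The theorem is derived from a uniform statement about finite stabilisers, Theorem~\ref{thm:bound}. That statement also applies to graphs with a prescribed local action. As a by-product it yields the bound conjectured by Weiss~\cite{Wei} for locally primitive graphs, and the extensions conjectured by Praeger~\cite{Pra} and by Poto\v cnik, Spiga and Verret~\cite{PSV}. Earlier cases of these conjectures include Tutte's theorem on trivalent graphs~\cite{Tut}, the locally $2$-transitive case due to Weiss and Trofimov (see~\cite{Tro}), and the case of composition factors of bounded rank~\cite{PPSS}.

Three ingredients of the proof are classical. They are the reduction to $p$-groups of Thompson~\cite{Tho} and Wielandt~\cite{Wie}; the critical distance, and the shifting of critical pairs, from the amalgam method~\cite{Gol,Ste}; and the separation lemma of P.\,M.~Neumann~\cite{Neu}. The new step is a counting argument that links them. Given two vertices, we record in a subset of $\NN^2$ which pairs of balls about them carry non-commuting central subgroups. This set has many minimal elements, and one of them yields a commutator with boundedly many conjugates in \emph{both} vertex stabilisers. The bound does not depend on the distance between the vertices, and that is incompatible with the separation lemma.

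Section~\ref{sec:examples} gives two examples of approximable groups, which show the need for the hypotheses. Section~\ref{sec:basics} fixes notation, defines the condition under which stabilisers will be bounded, and records the separation lemma. Section~\ref{sec:centres} studies the centres of ball stabilisers. The counting argument and the proof of Theorem~\ref{thm:bound} occupy section~\ref{sec:pairs}. In section~\ref{sec:applications} we prove the main result and give the application to local actions. Some remarks and a question are collected in section~\ref{sec:questions}.

\section{Instructive examples}
\label{sec:examples}

We begin with a compactly generated group that is approximable but not simple.

\begin{example}
\label{ex:lamplighter}
Let $X$ be the graph on $\ZZ\times\{0,1\}$ in which $(i,\alpha)$ is adjacent to $(j,\beta)$ whenever $|i-j|=1$. The group $G=C_2^{\ZZ}\rtimes\ZZ$ is a closed, vertex-transitive subgroup of $\Aut(X)$. Let $P_n\leq C_2^\ZZ$ be the group of $n$-periodic sequences. The subgroups $P_n\rtimes\ZZ$ are vertex-transitive, have vertex stabilisers of order $2^{n-1}$, and converge to~$G$.

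Every element of $G$ that fixes a vertex lies in $C_2^\ZZ$. Its conjugates therefore generate a group whose orbits have at most two points.
\end{example}

The next group is simple but not compactly generated. Groups of this kind were considered by Willis~\cite{Wil}.

\begin{example}
\label{ex:alt}
Partition $\NN$ into sets $B_1,B_2,\dots$ of size~$5$, and let $A$ be the finitary alternating group on~$\NN$. Let $G$ be the group generated by $A$ and $U=\prod_i\Alt(B_i)$, topologised so that $U$ is compact and open. Every non-trivial normal subgroup of $G$ contains the dense subgroup $A$, and so $G$ is topologically simple. It is the limit of the finite groups $\Alt(B_1\cup\dots\cup B_n)$.
\end{example}

When a group is both compactly generated and simple, finitely many conjugates of any non-identity element generate a cocompact subgroup. We shall see that this property passes, in a uniform way, to nearby subgroups and that it forces their finite stabilisers to be small.

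\section{Background material and notation}
\label{sec:basics}

We write $\NN=\{0,1,2,\dots\}$ and $[x,y]=xyx^{-1}y^{-1}$. If $x$ is an element and $H$ a subgroup of a group, then $x^H=\{hxh^{-1}\mid h\in H\}$. It is not assumed that $x\in H$.

\subsection{Groups acting on graphs}

Let $X$ be a connected graph of finite valency $d\geq2$, with distance function $\delta$, and let $B(v,t)$ be the ball of radius $t$ about the vertex~$v$. Let $\Gamma\leq\Aut(X)$ be vertex-transitive. The stabiliser of $v$ is denoted by $\Gamma_v$ and the pointwise stabiliser of $B(v,t)$ by $\Gamma_v^{[t]}$. Since $|B(v,t)|\leq d^{t+1}$, we have
\[
|\Gamma_v:\Gamma_v^{[t]}|\leq\kappa(t):=(d^{t+1})!\,.
\]
A \emph{family} is an assignment of a subgroup $Y_v\leq\Gamma_v$ to each vertex $v$ such that $Y_{gv}=gY_vg^{-1}$ for all $g\in\Gamma$. In particular, $Y_v$ is normal in~$\Gamma_v$.

\begin{lemma}
\label{lem:basic}
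\begin{enumerate}[(i)]
\item\label{basic:class} For all $x\in\Gamma$ and all vertices $u,v$ we have $|x^{\Gamma_u}|\leq d^{\delta(u,v)}|x^{\Gamma_v}|$.
\item\label{basic:family} If $(Y_v)$ is a family and $Y_v\leq Y_u$ whenever $u$ and $v$ are adjacent, then $Y_v=\triv$.
\item\label{basic:norm} Suppose that every orbit of $\Lambda\leq\Gamma$ meets $B(v,r)$. Then every subgroup of $\Gamma_v^{[r]}$ normalised by $\Lambda$ is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~(i) holds because $\Gamma_u\cap\Gamma_v$ has index at most $d^{\delta(u,v)}$ in~$\Gamma_u$. In part~(ii), connectedness implies that $Y_v$ does not depend on $v$, so it fixes every vertex. In part~(iii), the subgroup fixes $\lambda B(v,r)$ pointwise for every $\lambda\in\Lambda$, and these sets cover~$X$.
\end{proof}

\begin{definition}
An automorphism $x$ of $X$ \emph{escapes at} the vertex $v$ if it fixes $v$ and some neighbour of $v$, but does not fix every neighbour of~$v$. If $x\neq1$ fixes the vertex $w$, then the \emph{depth} of $x$ at $w$ is the largest $t$ such that $x$ fixes $B(w,t)$ pointwise.
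\end{definition}

If $x$ has depth $t\geq1$ at $w$, then $x$ escapes at some vertex at distance $t$ from~$w$. This observation will be used repeatedly.

\begin{definition}
\label{defn:sweeping}
Let $m$ and $r$ be positive integers. The vertex-transitive group $\Gamma$ is \emph{$(m,r)$-sweeping} if, whenever $x\in\Gamma$ escapes at a vertex $v$, there are $g_1,\dots,g_m\in\Gamma$ such that
\begin{enumerate}[(i)]
\item $\delta(v,g_iv)\leq r$ for each $i$, and
\item every orbit of $\langle g_1xg_1^{-1},\dots,g_mxg_m^{-1}\rangle$ on the vertices of $X$ meets $B(v,r)$.
\end{enumerate}
\end{definition}

By transitivity, it suffices to check the condition at one vertex~$v$.

\subsection{Cayley--Abels graphs and the Chabauty topology}
\label{sec:chabauty}

With the topology of pointwise convergence, $\Aut(X)$ is a locally compact group whose vertex stabilisers are compact and open. A subgroup is discrete if and only if its vertex stabilisers are finite.

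Let $G$ be a compactly generated, totally disconnected, locally compact group and let $U$ be a compact open subgroup. Then $G/U$ is the vertex set of a connected, locally finite, $G$-invariant graph $X$, called a \emph{Cayley--Abels graph} of $G$, see~\cite{KM}. If $G$ acts faithfully on $X$, then the action identifies $G$ with a closed subgroup of $\Aut(X)$.

A basic neighbourhood of a closed subgroup $H$ in the \emph{Chabauty topology} is specified by a compact set disjoint from $H$ and finitely many open sets meeting~$H$. It consists of the closed subgroups that miss the compact set and meet each of the open sets. Hence a locally compact group fails to be approximable by discrete subgroups exactly when it has finitely many non-empty open subsets such that no discrete subgroup meets them all.

\subsection{The separation lemma}

We need the separation lemma of~\cite{Neu} with a bound on the length of the separating element. The usual inductive proof supplies one, and we include it in order to keep track of the lengths. Define integers $\nu(k,l)$, for $k,l\in\NN$, by
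\[
\nu(0,l)=0,\qquad \nu(k,l)=2\nu(k-1,l+l^2)+l.
\]

\begin{lemma}
\label{lem:separation}
Let a group act on a set $\Omega$, and let $\Sigma$ be a symmetric generating set containing~$1$. Let $F,F'\subseteq\Omega$ with $|F|\leq k$ and $|F'|\leq l$. If every orbit that meets $F$ has more than $\nu(k,l)$ points, then there is $g\in\Sigma^{\nu(k,l)}$ with $gF\cap F'=\emptyset$.
\end{lemma}

\begin{proof}
We use induction on $k$. There is nothing to prove if $F$ is empty, so choose $y\in F$ and put $F_0=F\setminus\{y\}$. The sets $\Sigma^jy$ increase strictly until they exhaust the orbit of~$y$. Hence $|\Sigma^ly|>l$, and there is $h\in\Sigma^l$ such that $y\notin E:=h^{-1}F'$.

Put $\nu'=\nu(k-1,l+l^2)$. For each $\omega\in E\cap\Sigma^{\nu'}y$ choose $h_\omega\in\Sigma^{\nu'}$ with $h_\omega y=\omega$. The union of $E$ and all the sets $h_\omega E$ has at most $l+l^2$ points. By induction there is $g_0\in\Sigma^{\nu'}$ such that $g_0F_0$ is disjoint from this union. If $g_0y\notin E$, put $g_1=g_0$. If $g_0y=\omega\in E$, put $g_1=h_\omega^{-1}g_0$; then $g_1y=y\notin E$ and $g_1F_0\cap E=\emptyset$. In both cases $g_1F\cap E=\emptyset$, and $g=hg_1$ is as required.
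\end{proof}

\section{Sweeping groups and their central subgroups}
\label{sec:centres}

In this section and the next, $\Gamma\leq\Aut(X)$ is vertex-transitive and $(m,r)$-sweeping, and has finite vertex stabilisers. A \emph{constant} is a number depending only on $d$, $m$ and~$r$.

\subsection{Conjugates of an escaping element}

The sweeping condition converts a bound on the number of conjugates of one element into a bound on the order of a subgroup.

\begin{lemma}
\label{lem:order}
Let $(Y_u)$ be a family and suppose that $x\in\Gamma$ escapes at~$v$. Then
\[
|Y_v|\leq\kappa(r)\max_{u\in B(v,r)}|x^{Y_u}|^m.
\]
\end{lemma}

\begin{proof}
Take $g_1,\dots,g_m$ as in Definition~\ref{defn:sweeping}, and put $x_i=g_ixg_i^{-1}$ and $u_i=g_i^{-1}v$. Then $u_i\in B(v,r)$, and the centraliser of $x_i$ in $Y_v$ has index $|x_i^{Y_v}|=|x^{Y_{u_i}}|$. The intersection of these $m$ centralisers meets $\Gamma_v^{[r]}$ trivially, by Lemma~\ref{lem:basic}(iii), and so has order at most $\kappa(r)$.
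\end{proof}

For a positive integer $M$ and a vertex $v$, define
\[
F_v(M)=\left\{x\in\Gamma_v^{[1]}\ \middle|\ x\neq1\text{ and }|x^{\Gamma_v}|\leq M\right\}.
\]
Note that $F_{gv}(M)=gF_v(M)g^{-1}$ for every $g\in\Gamma$.

\begin{lemma}
\label{lem:few}
We have $|F_v(M)|\leq\kappa(r)(d^rM)^m$.
\end{lemma}

\begin{proof}
We may assume that $F_v(M)$ is not empty. Choose $x\in F_v(M)$ whose depth $t$ at $v$ is least. Then $t\geq1$, and $x$ escapes at a vertex $w$ with $\delta(v,w)=t$. The groups $Y_u=\langle F_u(M)\rangle$ form a family, and $Y_u\leq\Gamma_u^{[t]}$.

Let $u\in B(w,r)$. Since $\delta(u,v)\leq t+r$, the ball $B(u,t)$ contains a vertex $v'$ with $\delta(v,v')\leq r$. Hence $Y_u\leq\Gamma_{v'}$, and Lemma~\ref{lem:basic}(i) gives $|x^{Y_u}|\leq d^rM$. Now apply Lemma~\ref{lem:order} at~$w$.
\end{proof}

\subsection{Centres of ball stabilisers}

Put $\rho=2r+2$. The next lemma is the Thompson--Wielandt argument adapted to sweeping groups, compare~\cite{Tho,Wie,CLB}. For a finite group $N$, we write $E(N)$ for the subgroup generated by its components, $O_p(N)$ for its largest normal $p$-subgroup, and $O^p(N)$ for its smallest normal subgroup of $p$-power index.

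\begin{lemma}
\label{lem:pgroup}
The group $\Gamma_v^{[\rho]}$ is a $p$-group for some prime~$p$.
\end{lemma}

\begin{proof}
Put $N_v=\Gamma_v^{[1]}$, which we may assume to be non-trivial. If $O_p(N_v)\neq\triv$ for some prime $p$, put $Y_v=O_p(N_v)$. Otherwise put $Y_v=E(N_v)$ and let $p$ be any prime. In both cases $(Y_v)$ is a family of non-trivial groups.

If $D$ is subnormal in $N_v$, then $Y_v$ normalises $O^p(D)$. In the first case this is because $D$ is subnormal of $p$-power index in $DY_v$, so that $O^p(D)=O^p(DY_v)$. In the second case, each component of $N_v$ either lies in $D$ or centralises $D$, by~\cite[6.5.2]{KS}.

Suppose that $Y_v\leq\Gamma_v^{[2]}$, and let $u$ be adjacent to~$v$. Then $Y_v\leq N_u\leq\Gamma_v$, so that $Y_v$ is normal in $N_u$ and hence $Y_v\leq Y_u$. This contradicts Lemma~\ref{lem:basic}(ii). Therefore some $x\in Y_v$ escapes at a neighbour $u$ of~$v$.

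Take $g_1,\dots,g_m$ as in Definition~\ref{defn:sweeping} for $x$ and $u$, and put $v_i=g_iv$ and $D=\Gamma_u^{[\rho]}$. Since $\delta(u,v_i)\leq r+1$, we have $D\leq\Gamma_{v_i}^{[r+1]}\leq\Gamma_u$. Hence
\[
D\trianglelefteq\Gamma_{v_i}^{[r+1]}\trianglelefteq N_{v_i},
\]
and so $g_ixg_i^{-1}\in Y_{v_i}$ normalises $O^p(D)$ for each~$i$. By Lemma~\ref{lem:basic}(iii), $O^p(D)=\triv$.
\end{proof}

If $\Gamma_v^{[\rho]}$ is trivial then $|\Gamma_v|\leq\kappa(\rho)$. Until Theorem~\ref{thm:bound} we assume that it is not. By Lemma~\ref{lem:pgroup}, the centres
\[
Z_v=Z\big(\Gamma_v^{[\rho]}\big)
\]
then form a family of non-trivial groups. Every element of $\Gamma$ that fixes $B(v,\rho)$ pointwise centralises $Z_v$. In particular, by Lemma~\ref{lem:basic}(i),
\begin{equation}
\label{eq:class}
|z^{\Gamma_u}|\leq\kappa(\rho)\,d^{\delta(u,v)}\qquad\text{for all $z\in Z_v$ and all vertices $u$.}
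\end{equation}

\begin{definition}
The \emph{critical distance} $b$ is the largest integer such that $Z_v\leq\Gamma_v^{[b]}$. For $a\in\NN$ put
\[
V_a(v)=\langle Z_u\mid u\in B(v,a)\rangle.
\]
\end{definition}

We have $b\geq\rho$. If $a\leq b$, then $V_a(v)\leq\Gamma_v^{[b-a]}$ and the groups $V_a(v)$ form a family.

\begin{lemma}
\label{lem:exponential}
There is an integer constant $K$ such that $|\Gamma_v|\leq K^b$.
\end{lemma}

\begin{proof}
Some $z\in Z_v$ escapes at a vertex $w$ with $\delta(v,w)=b$. Apply Lemma~\ref{lem:order} at $w$ to the family $(\Gamma_u)$. By~\eqref{eq:class}, this gives $|\Gamma_w|\leq\kappa(r)(\kappa(\rho)d^{b+r})^m$. We may take $K=\kappa(r)(\kappa(\rho)d^{r+1})^m$.
\end{proof}

It therefore remains to bound~$b$. For a positive integer $L$, let $\sigma(L)$ be the least integer such that $2^{\sigma(L)-r}>\kappa(r)L^m$.

\begin{lemma}
\label{lem:rank}
If $\sigma(L)\leq b$ and $x\in\Gamma$ escapes at $v$, then $x$ has more than $L$ conjugates under $V_{\sigma(L)}(v)$.
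\end{lemma}

\begin{proof}
Suppose that $V_{a+1}(v)=V_a(v)$ for some $a\leq b$. Then $V_a(u)\leq V_a(v)$ for every neighbour $u$ of $v$, and by transitivity the same holds for every pair of adjacent vertices. This contradicts Lemma~\ref{lem:basic}(ii). Hence $|V_a(v)|\geq2^a$ for all $a\leq b$.

Now apply Lemma~\ref{lem:order} to the family $Y_u=V_{\sigma(L)-r}(u)$. Since $|Y_v|>\kappa(r)L^m$, there is $u\in B(v,r)$ with $|x^{Y_u}|>L$. Finally, $Y_u\leq V_{\sigma(L)}(v)$.
\end{proof}

We fix three further constants:
\[
s_0=\sigma(1),\qquad L_0=\kappa(\rho)d^{s_0},\qquad s=\rho+\sigma(L_0).
\]
Observe that $s\geq s_0$ and $s\geq\rho$. The case $L=1$ of Lemma~\ref{lem:rank} has the following consequence.

\begin{corollary}
\label{cor:depth}
Suppose that $b\geq s_0$. If $x\in\Gamma$ has depth $t\geq1$ at $w$, then $x$ does not centralise $V_{t+s_0}(w)$.
\end{corollary}

\begin{proof}
The element $x$ escapes at some $u$ with $\delta(w,u)=t$, and $V_{s_0}(u)\leq V_{t+s_0}(w)$.
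\end{proof}

\section{Non-commuting pairs}
\label{sec:pairs}

Let $n$ be a positive integer, let $w$ and $w'$ be vertices with $\delta(w,w')\leq n$, and suppose that
\begin{equation}
\label{eq:large}
b\geq8n+6s+6.
\end{equation}
We shall show that $F_w(M)$ and $F_{w'}(M)$ intersect for a constant $M$. It is essential that $M$ does not depend on~$n$.

\subsection{The non-commuting set and its corners}

Order $\NN^2$ componentwise and define
\[
S=\left\{(a,a')\in\NN^2\ \middle|\ [V_a(w),V_{a'}(w')]\neq\triv\right\}.
\]
Thus $(a,a')\in S$ if and only if $[Z_v,Z_u]\neq\triv$ for some $v\in B(w,a)$ and $u\in B(w',a')$. The minimal elements of $S$ will be called \emph{corners}. Every element of $S$ lies above a corner, and distinct corners differ in both coordinates. Put $h=\lceil(b+s_0)/2\rceil$.

\begin{lemma}
\label{lem:S}
\begin{enumerate}[(i)]
\item If $(a,a')\in S$, then $a+a'>b-\rho-n$.
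\item We have $(h,h+n)\in S$.
\item Suppose that $(a,a')\in S$, that $1\leq a\leq b-n-1$ and that $a'+s\leq b-n-1$. Then $(a-1,a'+s)\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $a+a'\leq b-\rho-n$, and let $v\in B(w,a)$ and $u\in B(w',a')$. Then $\delta(v,u)\leq b-\rho$. Hence $Z_v$ fixes $B(u,\rho)$ pointwise and centralises~$Z_u$.

(ii) Some element of $Z_v$ has depth $b$ at~$v$. By Corollary~\ref{cor:depth}, there is a vertex $u$ with $\delta(v,u)\leq b+s_0$ and $[Z_v,Z_u]\neq\triv$. The vertices $v$ and $u$ lie in a common ball of radius~$h$. After translating them by an element of $\Gamma$, we may suppose that this ball is $B(w,h)$, which is contained in $B(w',h+n)$.

(iii) Choose $v\in B(w,a)$, $u\in B(w',a')$ and $y\in Z_v$ such that $y$ does not centralise $Z_u$. Put $H=V_{a'+s}(w')$. We estimate $|y^H|$ in two ways.

Since $\delta(v,w')\leq a+n\leq b-1$, the element $y$ fixes $B(w',1)$ pointwise. It does not fix $B(u,\rho)$ pointwise. Its depth $t$ at $w'$ therefore satisfies $1\leq t<a'+\rho$, and $y$ escapes at a vertex $u'$ with $\delta(w',u')=t$. Since $s=\rho+\sigma(L_0)$, we have $V_{\sigma(L_0)}(u')\leq H$. Hence Lemma~\ref{lem:rank} gives
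\[
|y^H|>L_0.
\]

Now suppose that $(a-1,a'+s)\notin S$, so that $H$ centralises $V_{a-1}(w)$. Since $a'+s\leq b-n-1$, the group $H$ fixes $B(w,1)$ pointwise. By Corollary~\ref{cor:depth}, each non-identity element of $H$ has depth at least $a-s_0$ at~$w$. As $\delta(w,v)\leq a$, it follows that $H$ fixes a vertex within distance $s_0$ of~$v$. Then~\eqref{eq:class} gives $|y^H|\leq\kappa(\rho)d^{s_0}=L_0$, a contradiction.
\end{proof}

The step in part~(iii) has bounded size, however far apart $w$ and $w'$ may be. The number of corners is therefore at least a fixed multiple of~$b$.

\begin{corollary}
\label{cor:corners}
There are more than $b/(4s)$ corners $(a,a')$ with $1\leq a,a'\leq b-n-1$.
\end{corollary}

\begin{proof}
Since $h\leq(b+s+1)/2$, it follows from~\eqref{eq:large} that
\[
h+n+b/4\leq b-n-1-s.
\]
Suppose that $(a,a')\in S$ and that $a,a'\leq h+n+b/4$. By Lemma~\ref{lem:S}(i), both $a$ and $a'$ exceed $s+1-\rho\geq1$. Hence $(a,a')$ lies in the stated range and satisfies the hypotheses of Lemma~\ref{lem:S}(iii).

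By Lemma~\ref{lem:S}(ii) there is a corner $(a_0,a'_0)\leq(h,h+n)$. Suppose that a corner $(a_j,a'_j)\leq(h,h+n+js)$ has been chosen, where $j\leq b/(4s)$. By the previous paragraph, $(a_j-1,a'_j+s)$ belongs to $S$, and we choose a corner $(a_{j+1},a'_{j+1})$ below it. The corners $(a_j,a_j')$ with $0\leq j\leq b/(4s)$ lie in the stated range, and they are distinct because $a_0>a_1>\cdots$.
\end{proof}

\subsection{Commutators with few conjugates}

For $0\leq a\leq b$, let $C_a(v)$ be the centraliser of $V_a(v)$ in $\Gamma_v$. Both $V_a(v)$ and $C_a(v)$ are normal in~$\Gamma_v$. For $1\leq a\leq b$ put
\[
\theta_a=|V_a(v):V_{a-1}(v)|\cdot|C_{a-1}(v):C_a(v)|.
\]
This number does not depend on~$v$. By Lemma~\ref{lem:exponential},
\begin{equation}
\label{eq:theta}
\prod_{a=1}^b\theta_a\leq|\Gamma_v|^2\leq K^{2b}.
\end{equation}

\begin{lemma}
\label{lem:commutator}
Let $1\leq a\leq b$, $x\in C_{a-1}(v)$ and $y\in V_a(v)$. Then $[x,y]$ has at most $\theta_a$ conjugates under~$\Gamma_v$.
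\end{lemma}

\begin{proof}
Every $\Gamma_v$-conjugate of $[x,y]$ has the form $[x_1,y_1]$ with $x_1\in C_{a-1}(v)$ and $y_1\in V_a(v)$. If $c\in C_a(v)$, then $c$ commutes with $y_1$ and so $[x_1c,y_1]=[x_1,y_1]$. If $e\in V_{a-1}(v)$, then $e$ commutes with $x_1$ and so $[x_1,y_1e]=[x_1,y_1]$. Hence $[x_1,y_1]$ is determined by the cosets $x_1C_a(v)$ and $y_1V_{a-1}(v)$.
\end{proof}

\begin{proposition}
\label{prop:meet}
Let $M=K^{16s}$. If $\delta(w,w')\leq n$ and $b\geq8n+6s+6$, then
\[
F_w(M)\cap F_{w'}(M)\neq\emptyset.
\]
\end{proposition}

\begin{proof}
The corners given by Corollary~\ref{cor:corners} have distinct first coordinates and distinct second coordinates. By~\eqref{eq:theta}, the product of the numbers $\theta_a\theta_{a'}$ over these corners is at most $K^{4b}$. There are more than $b/(4s)$ factors, and so one of the corners, $(a,a')$ say, satisfies $\theta_a\theta_{a'}\leq M$.

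Choose $x\in V_{a'}(w')$ and $y\in V_a(w)$ with $z=[x,y]\neq1$. Since $a,a'\leq b-n-1$, both $x$ and $y$ lie in $\Gamma_w^{[1]}\cap\Gamma_{w'}^{[1]}$, and hence so does~$z$. Since $(a-1,a')\notin S$, we have $x\in C_{a-1}(w)$, and Lemma~\ref{lem:commutator} gives $|z^{\Gamma_w}|\leq\theta_a\leq M$. Since $(a,a'-1)\notin S$, we have $y\in C_{a'-1}(w')$, and the same lemma applied to $z^{-1}=[y,x]$ gives $|z^{\Gamma_{w'}}|\leq\theta_{a'}\leq M$. Thus $z\in F_w(M)\cap F_{w'}(M)$.
\end{proof}

\subsection{The bound on stabilisers}

Proposition~\ref{prop:meet} says that a set of bounded size cannot be separated from itself by a short conjugation. Comparing this with Lemma~\ref{lem:separation} gives the desired bound.

\begin{theorem}
\label{thm:bound}
There is a function $f$ with the following property. Let $X$ be a connected graph of valency $d\geq2$, and let $\Gamma\leq\Aut(X)$ be vertex-transitive and $(m,r)$-sweeping. If the vertex stabilisers of $\Gamma$ are finite, then they have order at most $f(d,m,r)$.
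\end{theorem}

\begin{proof}
Fix a vertex~$w$. If $\Gamma_w^{[\rho]}$ is trivial then $|\Gamma_w|\leq\kappa(\rho)$, so assume that it is not. Define constants
\[
M=K^{16s},\qquad k=\kappa(r)(d^rM)^m,\qquad n=\nu(k,k),
\]
and put $F=F_w(M)$. By Lemma~\ref{lem:few}, $|F|\leq k$.

Suppose first that some $x\in F$ has at most $n$ conjugates in~$\Gamma$. Since $x$ has positive depth at $w$, it escapes at some vertex. Lemma~\ref{lem:order}, applied to the family $(\Gamma_u)$, then gives $|\Gamma_w|\leq\kappa(r)n^m$.

Otherwise, consider the action of $\Gamma$ on itself by conjugation. The set $\Sigma=\{g\in\Gamma\mid\delta(w,gw)\leq1\}$ is symmetric and contains~$1$. It generates $\Gamma$ because $X$ is connected and $\Gamma$ is vertex-transitive. By Lemma~\ref{lem:separation} there is $g\in\Sigma^n$ with $gFg^{-1}\cap F=\emptyset$. Put $w'=gw$. Then $\delta(w,w')\leq n$ and $F_w(M)\cap F_{w'}(M)=\emptyset$. Proposition~\ref{prop:meet} shows that $b<8n+6s+6$, and hence $|\Gamma_w|\leq K^{8n+6s+6}$ by Lemma~\ref{lem:exponential}.
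\end{proof}

\section{Applications}
\label{sec:applications}

\subsection{Approximation by discrete subgroups}

We first treat closed groups of automorphisms of a graph. The discrete groups in the next statement need not be contained in~$G$.

\begin{theorem}
\label{thm:graph}
Let $X$ be a connected, locally finite graph and let $G$ be a closed, non-discrete, vertex-transitive subgroup of $\Aut(X)$. Suppose that the normal closure in $G$ of each non-identity element of $G_v$ has finitely many orbits on vertices. Then $G$ has a neighbourhood, in the Chabauty space of $\Aut(X)$, that contains no discrete group.
\end{theorem}

\begin{proof}
Since $G$ is non-discrete, the valency $d$ of $X$ is at least~$2$. Let $T$ be the set of all automorphisms of $X$ that escape at~$v$. It is a finite union of cosets of $\Aut(X)_v^{[1]}$ and is therefore compact.

Let $x\in T\cap G$. Choose $r_x\geq1$ such that every orbit of the normal closure of $x$ meets $B(v,r_x)$. Since $B(v,r_x+1)$ is finite, there are finitely many elements $g_{x,i}\in G$ such that the group $\Lambda$ generated by the conjugates $g_{x,i}\,x\,g_{x,i}^{-1}$ satisfies
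\begin{equation}
\label{eq:cover}
B(v,r_x+1)\subseteq\Lambda B(v,r_x).
\end{equation}
For any $\Lambda\leq\Aut(X)$ satisfying~\eqref{eq:cover}, the set $\Lambda B(v,r_x)$ contains all neighbours of its members, and so every orbit of $\Lambda$ meets $B(v,r_x)$. Moreover, \eqref{eq:cover} is witnessed by the images of finitely many vertices under finitely many words in $x$ and the $g_{x,i}$. Hence there are open neighbourhoods $W_x$ of $x$ and $W_{x,i}$ of $g_{x,i}$ in $\Aut(X)$ such that~\eqref{eq:cover} remains true when $x$ and the $g_{x,i}$ are replaced by arbitrary elements of these neighbourhoods. We may also require each element of $W_{x,i}$ to map $v$ to $g_{x,i}v$.

By compactness, there is a finite set $I\subseteq T\cap G$ such that the sets $W_x$ with $x\in I$ cover $T\cap G$. Choose $m$ to bound the number of elements $g_{x,i}$ for each $x\in I$. Choose $r$ to bound all the numbers $r_x$ and $\delta(v,g_{x,i}v)$ with $x\in I$. Since $G_v$ is infinite, there is a finite collection $\mathcal O$ of more than $f(d,m,r)$ pairwise disjoint open subsets of $\Aut(X)_v$, each of which meets~$G$.

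The closed subgroups $\Gamma\leq\Aut(X)$ with the following properties form a neighbourhood of~$G$:
\begin{enumerate}[(a)]
\item $\Gamma$ meets $\{g\mid gv=u\}$ for each neighbour $u$ of $v$;
\item $\Gamma$ misses the compact set $T\setminus\bigcup_{x\in I}W_x$, and meets every $W_{x,i}$ with $x\in I$;
\item $\Gamma$ meets every member of $\mathcal O$.
\end{enumerate}
Such a group $\Gamma$ is vertex-transitive by~(a). By~(b), each of its elements that escapes at $v$ lies in some $W_x$ with $x\in I$, and conjugating elements can be chosen from the sets $\Gamma\cap W_{x,i}$, with repetitions if necessary. Hence $\Gamma$ is $(m,r)$-sweeping. By~(c), $|\Gamma_v|>f(d,m,r)$. It follows from Theorem~\ref{thm:bound} that $\Gamma_v$ is infinite, and so $\Gamma$ is not discrete.
\end{proof}

\begin{corollary}
\label{cor:cocompact}
Let $G$ be a compactly generated, totally disconnected, locally compact group that is neither discrete nor compact. Suppose that $G$ has a compact open subgroup $U$ such that every closed normal subgroup meeting $U$ non-trivially is cocompact. Then $G$ is not approximable by discrete subgroups.
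\end{corollary}

\begin{proof}
Let $X$ be a Cayley--Abels graph with vertex set $G/U$. The kernel of the action is a compact normal subgroup contained in~$U$. It is not cocompact, because $G$ is not compact, and so it is trivial. Thus $G$ is a closed subgroup of $\Aut(X)$. If $1\neq x\in U$, then the normal closure of $x$ has the same orbits as its topological closure, which is cocompact. There are therefore finitely many of these orbits, and Theorem~\ref{thm:graph} applies.
\end{proof}

The main result now follows.

\begin{theorem}
\label{thm:main}
Let $G$ be a non-discrete, compactly generated, topologically simple, locally compact group. Then $G$ is not approximable by discrete subgroups. That is, there are non-empty open sets $O_1,\dots,O_k\subseteq G$ such that $\langle g_1,\dots,g_k\rangle$ is non-discrete whenever $g_i\in O_i$ for each~$i$.
\end{theorem}

\begin{proof}
The group $G$ is either connected or totally disconnected. In the first case it is a Lie group, by the Gleason--Yamabe theorem, and is not nilpotent. The claim then follows from the theorem that a connected Lie group approximable by discrete subgroups is nilpotent~\cite{Toy,Kur}. In the second case $G$ is not compact, because a topologically simple profinite group is finite. Corollary~\ref{cor:cocompact} then applies with any compact open subgroup~$U$. The second formulation is equivalent to the first by subsection~\ref{sec:chabauty}.
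\end{proof}

A dense subgroup meets each of the sets $O_i$, and so we obtain the following.

\begin{corollary}
Let $G$ be as in Theorem~\ref{thm:main}. Then every dense subgroup of $G$ has a finitely generated subgroup that is not discrete. In particular, the union of an ascending chain of lattices in $G$ is never dense.
\end{corollary}

\subsection{Graphs with semiprimitive local action}

A transitive permutation group is \emph{semiprimitive} if each of its normal subgroups is transitive or semiregular. Primitive and quasiprimitive groups are semiprimitive, and so the next statement contains the conjectures of~\cite{Wei} and~\cite{Pra} as well as that of~\cite{PSV}.

\begin{corollary}
\label{cor:weiss}
Let $X$ be a connected graph of valency $d\geq2$ and let $\Gamma\leq\Aut(X)$ be vertex-transitive with finite vertex stabilisers. If $\Gamma_v$ induces a semiprimitive group on the neighbours of $v$, then $|\Gamma_v|\leq f(d,2d,1)$.
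\end{corollary}

\begin{proof}
It suffices to show that $\Gamma$ is $(2d,1)$-sweeping. Suppose that $x\in\Gamma$ escapes at~$v$. The group induced on the neighbours of $v$ by the normal closure of $x$ in $\Gamma_v$ is not semiregular, and so it is transitive. By adjoining conjugates one at a time so as to reduce the number of orbits, we find $g_1,\dots,g_d\in\Gamma_v$ such that $\Lambda_0=\langle g_ixg_i^{-1}\mid1\leq i\leq d\rangle$ is transitive on the neighbours of~$v$.

Choose $g\in\Gamma$ such that $u=gv$ is adjacent to $v$, and put $g_{d+i}=gg_i$. The $2d$ conjugates $g_ixg_i^{-1}$ generate $\Lambda=\langle\Lambda_0,g\Lambda_0g^{-1}\rangle$. Every neighbour of $v$ lies in $\Lambda u$ and every neighbour of $u$ lies in $\Lambda v$. Since $X$ is connected, every vertex lies in $\Lambda v\cup\Lambda u$.
\end{proof}

\section{Comments and Questions}
\label{sec:questions}

\begin{remark}
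Approximability by discrete subgroups passes to open subgroups and to quotients by compact normal subgroups. Hence, if $G$ is as in Theorem~\ref{thm:main} and $H$ is any totally disconnected, locally compact group, then $G\times H$ is not approximable.
\end{remark}

\begin{remark}
The function $f$ in Theorem~\ref{thm:bound} can be read off from the proof, but it is very large, mainly because of the recursion in Lemma~\ref{lem:separation}. No attempt has been made to optimise it. The graph $X$ may be finite or infinite, since only the stabilisers are required to be finite.
\end{remark}

\begin{remark}
For connected Lie groups, approximability forces nilpotence. Examples~\ref{ex:lamplighter} and~\ref{ex:alt} show that nothing so strong holds for totally disconnected groups. Corollary~\ref{cor:cocompact} does show that a compactly generated, approximable, totally disconnected group which is neither discrete nor compact has a closed normal subgroup that is neither discrete nor cocompact. Must such a group have an infinite discrete quotient? The difficulty in iterating the corollary is that the image of a discrete subgroup modulo a non-compact normal subgroup need not be discrete.
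\end{remark}

\end{document}
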